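\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Dilute gases with degenerate kinetic energy]{Ground state energy of
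dilute quantum gases with degenerate kinetic energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a two-dimensional gas with short-range repulsion whose kinetic
energy vanishes quadratically on a closed convex curve, as it does for Rashba
spin-orbit coupling and for moat bands. We prove that for bosons the ground
state energy per particle at low density $\rho$ is of order $\rho^{4/3}$. This
excludes the lower energies predicted for composite fermion states. For
fermions the exponent is $3/2$. The proof iterates a two-body estimate under
parabolic rescaling.
\end{abstract}

\maketitle

\section{Introduction and main results}

Gases of particles whose kinetic energy is minimal on a whole curve of momenta
are modelled by Hamiltonians of the form
\begin{align}\label{eq:H}
 H_N=\sum_{i=1}^N T(D_i)+\sum_{i<j}v(x_i-x_j)
 \quad\text{in } L^2(\R^2;\C^\nu)^{\otimes N},
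\end{align}
where $D=-\I\nabla$, the symbol $T\geq0$ degenerates on a closed curve $S$, and
$v\geq0$ has short range. Standard examples are the ``moat''
$T(\xi)=(|\xi|-1)^2$ and the Rashba Hamiltonian, a $2\times2$ symbol with
eigenvalues $(|\xi|\pm1)^2$. The one-body theory of degenerate kinetic energies
is well developed. Arbitrarily weak attractive potentials bind, and the
eigenvalues are governed by an operator on $S$, see \cite{LSW,BGP,FHNS,HS}.
Cuenin and Merz \cite{CM} used the Tomas--Stein theorem to extend the weak
coupling asymptotics to potentials with $L^{(d+1)/2}$ decay, an exponent
dictated by the Knapp example. Our goal is to determine what the degeneracy does
to the many-body problem at low density.

For $T(\xi)=|\xi|^2$ the energy per particle of the planar Bose gas at density
$\rho$ is asymptotically $4\pi\rho/|\ln\rho|$ \cite{LY01}. In the degenerate
case even the power of $\rho$ has been in dispute. The renormalization group
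analysis of Gopalakrishnan, Lamacraft, and Goldbart \cite{GLG} and the
anisotropic Wigner crystal of Berg, Rudner, and Kivelson \cite{BRK} lead to
$\rho^{4/3}$. Sedrakyan, Kamenev, and Glazman \cite{SKG} argued that Rashba
bosons do better by forming composite fermions, with energy $\rho^{3/2}$. For
moat bands, composite fermion states with energy of order $\rho^2$ up to
logarithms have been proposed \cite{SGK14,SGK15,WS}. We know of no earlier
rigorous lower bound that decides between these predictions.

We make the following assumptions.
\begin{enumerate}
\item[(A1)] $S\subset\R^2$ is a smooth simple closed curve with nowhere
vanishing curvature. The symbol $T$ is a continuous, polynomially bounded,
Hermitian $\nu\times\nu$ matrix with $T(\xi)\gtrsim\min\{\dist(\xi,S)^2,1\}$.
\item[(A2)] Near some point $\xi_*\in S$ there is a smooth field of unit vectors
$\bu(\xi)\in\C^\nu$ with
$\langle\bu(\xi),T(\xi)\bu(\xi)\rangle\lesssim\dist(\xi,S)^2$.
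\item[(A3)] $v:\R^2\to[0,\infty]$ is even, measurable, compactly supported, and
bounded below by a positive constant near the origin.
\end{enumerate}
Hard cores are allowed. Let $\Lambda=[0,L]^2$ with $L^2=N/\rho$. We denote by
$E^+(N,\rho)$ and $E^-(N,\rho)$ the infimum of the quadratic form of $H_N$ over
normalized symmetric, respectively antisymmetric, functions supported in
$\Lambda^N$.

\begin{theorem}\label{thm:main}
Assume {\rm(A1)--(A3)}. There are $c,C,\rho_0>0$ such that
\begin{align}\label{eq:main}
 c\,\rho^{4/3}\leq\frac{E^+(N,\rho)}{N}\leq C\rho^{4/3}
\end{align}
for all $0<\rho\leq\rho_0$ and $N\geq1/\rho$.
\end{theorem}

Thus no bosonic state of \eqref{eq:H} attains the energies proposed for
composite fermions. Theorem \ref{thm:lattice} gives the same conclusion for
lattice bosons with on-site or hard-core repulsion, when the moat is convex and
not too large. For fermions we show in Theorem \ref{thm:fermi} that the energy
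per particle is $\rho^{3/2+o(1)}$, the exponent suggested by the variational
calculations in \cite{BRK,RB}. So dilute bosons have a \emph{higher} energy than
dilute fermions, by a power of the density. This cannot happen for
$T(\xi)=|\xi|^2$. We do not determine the constant in front of $\rho^{4/3}$, and
we do not identify the phase of the ground state.

The exponent comes from the Knapp example. A wave packet on a tube of size
$\ell\times\ell^{1/2}$ can have kinetic energy $O(\ell^{-2})$, and disjoint
tubes with $\ell^{3/2}\sim1/\rho$ give the upper bound, as in \cite{BRK}. The
content of Theorem \ref{thm:main} is the lower bound. The classical method
\cite{Dy,LY01,LPS} freezes all particles but one, or localizes to squares. Here
this is not enough: a solution of the Helmholtz equation can vanish at many
prescribed points at no cost, and a square contains tubes in many directions.

We retain Dyson's idea of trading kinetic energy for a softer interaction of
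longer range. We combine it with two tools from restriction theory. One is the
observation behind the $L^4$ argument of Fefferman and C\'ordoba \cite{Fe,Co},
that two points on a strictly convex arc are determined by their sum. For bosons
it implies that a low energy pair wave function is determined by its values near
the diagonal. The other is parabolic rescaling. We show that nearby particles
must move in almost the same direction, rescale the gas in that direction, and
repeat until the density is of order one.

We write $a\lesssim b$ if $a\leq Cb$ with a constant depending only on $T$ and
$v$, and indicate further dependence by subscripts. Constants $c,C$ may change
from line to line, and constants in exponents are absolute. We set
$\widehat f(\xi)=\int\e^{-\I x\cdot\xi}f(x)\,\rd x$, denote the inverse
transform by $f^\vee$, and put $\langle x\rangle=(1+|x|^2)^{1/2}$.

\section{Preliminaries}

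\subsection{Normalized curves}

Fix constants $B_3,B_4,\dots$ and $0<r_0\leq1/100$. They will be chosen in
Subsection \ref{ss:reduction} in terms of $T$ and $v$. We call
$h\in C^\infty(\R)$ \emph{normalized} if $h(0)=h'(0)=0$,
$\frac12\leq h''\leq2$, and $|h^{(k)}|\leq B_k$ for $k\geq3$. All estimates are
uniform in such $h$. We set
\begin{align*}
 \eta(\xi)=\xi_2-h(\xi_1),\qquad S_h=\{\eta=0\},\qquad
 \Omega_h=\{|\xi_1|\leq1,\ |\eta|\leq1\}.
\end{align*}
Fix smooth cutoffs with values in $[0,1]$ as follows. The function $\vartheta$
is supported in $[-1,1]$ and equals one on $[-\frac12,\frac12]$. The function
$\theta$ equals one on $(-\infty,100]$ and zero on $[200,\infty)$. Finally
$\zeta(\xi)=\vartheta(|\xi|/600)$. The kinetic energy will be measured by
\begin{align*}
 \sigma(\xi)=\theta(\xi_2)\big(\zeta(\xi)\eta(\xi)+\I(1-\zeta(\xi))\big).
\end{align*}
This symbol and all its derivatives are bounded. It equals $\eta$ for
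$|\xi|\leq100$ and vanishes on $S_h\cup\{\xi_2\geq200\}$. Moreover,
\begin{align}\label{eq:far}
 |\sigma(\xi)|+|\sigma(\xi')|\geq\tfrac12
 \quad\text{if } |\xi+\xi'|\leq30 \text{ and } \max\{|\xi|,|\xi'|\}>100.
\end{align}
Indeed, one of the two points has second coordinate at most $15$ and length at
least $70$. Since $h(t)\geq t^2/4$, we have $|\eta|\geq1$ and $\theta=1$ there.

For $K\geq1$ and $|a|\leq2$, put $e_a=(-h'(a),1)$ and define the parabolic
rescaling
\begin{align}\label{eq:rescale}
\begin{split}
 \xi&=(a,h(a))+K^{-1}\tilde\xi_1\,(1,h'(a))+K^{-2}\tilde\xi_2\,(0,1),\\
 x&=K\tilde x_1\,(1,0)+K^2\tilde x_2\,e_a .
\end{split}
\end{align}
Together with a modulation it acts unitarily on $L^2(\R^2)$. We have
$\rd x=K^3\rd\tilde x$ and $\eta=K^{-2}(\tilde\xi_2-\tilde h(\tilde\xi_1))$,
where $\tilde h(t)=K^2(h(a+t/K)-h(a)-h'(a)t/K)$ is again normalized.

\subsection{Systems of particles}\label{ss:systems}

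A \emph{wave function} is a symmetric (bosonic) or antisymmetric (fermionic)
element $\Psi\in L^2(\R^{2n};\cK)$, together with a normalized $h$. Here $\cK$
is an auxiliary Hilbert space, and $\Psi$ need not have norm one. We call $\Psi$
\emph{band-limited} if $\supp\widehat\Psi\subset\Omega_h^n$. Fix
$0\leq\varphi\in C_c^\infty(B(0,1))$ with integral one and put
$\varphi_R=R^{-2}\varphi(\cdot/R)$. We define
\begin{align*}
 \cN&=n\|\Psi\|^2,\qquad \cT=\sum_i\|\sigma(D_i)\Psi\|^2,\qquad
 \cW=\sum_{i\neq j}\int_{|x_i-x_j|\leq r_0}|\Psi|^2,\\
 \cC_{\lambda,R}&=\int|\Psi(x)|^2\int_{\R^2}
 \Big(\sum_i\varphi_R(z-x_i)-\lambda\Big)_+\rd z\,\rd x .
\end{align*}
The last quantity counts the particles in excess of density $\lambda$ on the
length scale $R$. If a particle at $y$ is added to a configuration, the inner
integral increases by an amount $f(y)$ with
\begin{align}\label{eq:increment}
 0\leq f\leq1,\qquad|\nabla f|\lesssim R^{-1}.
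\end{align}
A \emph{system} is a finite family of wave functions of the same statistics,
each with its own $n$, $\cK$, and $h$. The four functionals are summed over the
family.

Systems arise by localization in Fock space, cf.\ \cite{Le}. Let $J=(J_\tau)$ be
an isometry of the one-particle space into a finite direct sum. Then
$|J^{\otimes n}\Psi|^2$ is a measure on configurations of positions $x_i$ and
labels $\tau_i$, and we write $\E$ for integration against it. Fix $\tau$ and a
non-empty set of indices. The component of $J^{\otimes n}\Psi$ in which exactly
these particles have label $\tau$ is a wave function of their positions, if all
other variables are absorbed into $\cK$. We call the system of these components
the \emph{$\tau$-part} of $\Psi$.

\subsection{Weighted bounds}

We use the weights $\omega_R(x)=\langle x/R\rangle^{-4}$ on $\R^2$.

\begin{lemma}\label{lem:weight}
Let $b$ be a function on $\R^2$ with values in the bounded operators between two
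Hilbert spaces, and let $\|\partial^\alpha b\|\leq MR^{|\alpha|}$ for
$|\alpha|\leq4$. Then, for $k\in\{1,2\}$ and $z\in\R^2$,
\begin{align*}
 \int\omega_R(x-z)^k|b(D)f(x)|^2\,\rd x
 \lesssim M^2\int\omega_R(x-z)^k|f(x)|^2\,\rd x .
\end{align*}
\end{lemma}

\begin{proof}
We may take $R=1$ and $z=0$. The weighted norm of $f$ is a multiple of the
$H^{-2k}$ norm of $\widehat f$. Multiplication by $b^*$ is bounded on $H^{2k}$
by the Leibniz rule, and the claim follows by duality.
\end{proof}

\subsection{The two-body estimate}

Fix an even function $0\leq\beta\in C_c^\infty(B(0,r_0))$ with integral one, and
let $\beta_+=\beta$ and $\beta_-=\partial_1\beta$. For a two-particle wave
function with $\psi(x_2,x_1)=\pm\psi(x_1,x_2)$ we put
\begin{align*}
 \psi^\flat(X)=\int\beta_\pm(-r)\,\psi(X+\tfrac r2,X-\tfrac r2)\,\rd r,
 \quad\text{so that}\quad
 \|\psi^\flat\|^2\lesssim\int_{|x_1-x_2|\leq r_0}|\psi|^2 .
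\end{align*}
The next lemma recovers $\psi$ from $\psi^\flat$, up to an error controlled by
the local kinetic energy. We prove it in Appendix \ref{app}.

\begin{lemma}\label{lem:two}
Let $R\geq1$ and $|r|\leq2R$. Let $\chi,\chi'$ be supported in $\{|\xi|\leq5\}$
and satisfy
$|\partial^\alpha\chi|+|\partial^\alpha\chi'|\lesssim_\alpha R^{|\alpha|}$. In
each of the cases below there is a multiplier $m$, independent of $\psi$, such
that
\begin{align*}
 \big(\chi(D_1)\chi'(D_2)\psi\big)(X+\tfrac r2,X-\tfrac r2)
 =m(D)\psi^\flat(X)+\cR(X),
\end{align*}
where, for every $z\in\R^2$,
\begin{align*}
 \int_{|X-z|\leq2R}|\cR|^2\lesssim M^2R^{1/2}\sum_{i=1,2}
 \int\omega_R(x_1-z)\omega_R(x_2-z)|\sigma(D_i)\psi|^2 .
\end{align*}
\begin{enumerate}
\item[(a)] If $\chi=\chi'$, then $M=R^{19}$ and
$|m(p)|\lesssim\Theta\sum_{k=1}^{10}|\chi(\xi^k)|$, with points $\xi^k$
depending only on $p$ and $h$. Here $\Theta=1$ for bosons. For fermions,
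$\Theta$ is the supremum of $|(\xi-\xi')\cdot r|/|\xi_1-\xi_1'|$ over distinct
$\xi,\xi'\in S_h\cap\supp\chi$.
\item[(b)] If $|\xi_1-\xi_1'|\geq\delta$ on $\supp\chi\times\supp\chi'$, where
$0<\delta\leq1$, then $M=\delta^{-C}$ and $|m|\lesssim\delta^{-1}$.
\end{enumerate}
\end{lemma}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Outline of the proof}

The lower bound will follow once we show that every band-limited bosonic system
satisfies
\begin{align}\label{eq:key}
 \cC_{\lambda,R}\leq\tfrac14\cN+C\lambda^{-4/3}(\cT+\cW),
 \qquad R=\lambda^{-51/100},
\end{align}
for all small $\lambda>0$. Indeed, for a gas of density $\rho$ and
$\lambda=c\rho$ the left side is at least $\cN/2$.

To prove \eqref{eq:key} we cut $S_h$ into arcs of length about $1/K$, label the
particles by their arcs, and apply \eqref{eq:rescale} to each label. This
multiplies densities by $K^3$ and kinetic energies by $K^4$, which explains the
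exponent $4/3$. Two facts are needed. First, the new $\cW$ must be controlled by
the old $\cW$ and $\cT$ (Subsection \ref{ss:interaction}). Second, the excess
density must survive the labelling with almost no loss (Subsection
\ref{ss:step}). Both hold for either statistics. The iteration is carried out in
Subsection \ref{ss:iteration}.

For a configuration $x_1,\dots,x_n$ we write
\begin{align*}
 \mu(z)=\sum_k\omega_R(x_k-z),\qquad
 \mu_{ij}(z)=\sum_{k\neq i,j}\omega_R(x_k-z).
\end{align*}

\subsection{Upper bound}\label{ss:upper}

Use orthonormal coordinates in which the normal to $S$ at $\xi_*$ is the second
axis. Let $\bu_1$ be the first order Taylor polynomial of $\bu$ at $\xi_*$. By
(A1) and (A2), with $k=\xi-\xi_*$,
\begin{align*}
 \langle\bu_1(\xi),T(\xi)\bu_1(\xi)\rangle\lesssim k_2^2+|k|^4+|k|^{n_0}
\end{align*}
for some $n_0\geq4$. For a fixed bump function $g$, the normalization of
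$\bu_1(D)[\e^{\I\xi_*\cdot x}g(x_1/\ell^{1/2},x_2/\ell)]$ therefore has kinetic
energy $O(\ell^{-2})$. It is supported in a tube of size
$\ell^{1/2}\times\ell$. If $\ell=c\rho^{-2/3}$ with $c$ small, then $\Lambda$
contains $N$ translates of this tube whose mutual distances exceed the range of
$v$, because $L\geq1/\rho\gg\ell$. The symmetrized product of the corresponding
orbitals has no interaction energy, and its kinetic energy is $O(N\rho^{4/3})$.

\subsection{Bound for the interaction}\label{ss:interaction}

The wave function in the next proposition need not be band-limited.

\begin{proposition}\label{prop:dyson}
Let $R,B\geq1$. Let $(\chi_\tau)$ be at most $R$ functions with disjoint
supports in $\{|\xi|\leq5\}$, such that
$|\partial^\alpha\chi_\tau|\lesssim_\alpha R^{|\alpha|}$ and
$\|\omega_R^{-1}\chi_\tau^\vee\|_1\leq B$. Let $E_\tau\subset B(0,R)$ be sets
whose $1$-neighborhoods $E_\tau^+$ have area at most $A$. Let $\Theta$ bound the
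constant of Lemma \ref{lem:two}{\rm(a)} for all $\chi_\tau$ and $r\in E_\tau$.
Then
\begin{align*}
 \sum_\tau\sum_{i\neq j}\int_{x_i-x_j\in E_\tau}
 |\chi_\tau(D_i)\chi_\tau(D_j)\Psi|^2
 \lesssim(\Theta^2A+B^2RA^{1/2})\,\cW+R^C\cT .
\end{align*}
\end{proposition}

\begin{proof}
By symmetry the left side is $n(n-1)$ times the term with $(i,j)=(1,2)$. We
insert $1=(\pi R^2)^{-1}\int\one(|x_1-z|\leq R)\,\rd z$ and distinguish whether
$\mu_{12}(z)\leq C_0R^2$ or not, for a large constant $C_0$. This condition does
not involve $x_1$ or $x_2$.

\emph{Few neighbors.} We apply Lemma \ref{lem:two}(a) for fixed
$x_3,\dots,x_n$. In the terms containing $m=m_{\tau,r}$ we drop the condition on
$\mu_{12}$. As the supports are disjoint,
$\sum_\tau\int_{E_\tau}|m_{\tau,r}(p)|^2\rd r\lesssim\Theta^2A$ for every $p$.
By Plancherel, these terms contribute $O(\Theta^2A\cW)$. The remainders
contribute at most a constant times
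\begin{align*}
 R^Cn(n-1)\iint\one(\mu_{12}(z)\leq C_0R^2)\,
 \omega_R(x_1-z)\omega_R(x_2-z)|\sigma(D_1)\Psi|^2\,\rd x\,\rd z .
\end{align*}
The function $|\sigma(D_1)\Psi|^2$ is symmetric in $x_2,\dots,x_n$, and
\begin{align*}
 \sum_{j\geq2}\one(\mu_{1j}(z)\leq C_0R^2)\,\omega_R(x_j-z)\leq C_0R^2+1 .
\end{align*}
So this contribution is $O(R^C\cT)$.

\emph{Many neighbors.} Tile the plane by squares of diameter $r_0$. Let $k(y)$
be the number of particles in the square containing $y$, and put
$Q(z)^2=\int\omega_R(y-z)k(y)^2\,\rd y$. Let $k_1,Q_1,\mu_1$ be $k,Q,\mu$ with
the first particle omitted. With $G_\tau=\one_{E_\tau}*|\chi_\tau^\vee|$, the
Cauchy--Schwarz inequality gives, for any function $g$,
\begin{align*}
 \int_{x_1-x_2\in E_\tau}|\chi_\tau(D_2)g|^2\,\rd x_2
 \leq B\int G_\tau(x_1-x_2)|g|^2\,\rd x_2 .
\end{align*}
We use this with $g=\chi_\tau(D_1)\Psi$, weaken the condition to
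$\mu_1(z)>C_0R^2$, and symmetrize in $x_2,\dots,x_n$. The function
$G_\tau^+=\one_{E_\tau^+}*|\chi_\tau^\vee|$ satisfies
$\|\omega_R^{-1/2}G_\tau^+\|_2\lesssim BA^{1/2}$ by Young's inequality. Hence,
for $|x_1-z|\leq R$,
\begin{align*}
 \sum_{j\geq2}G_\tau(x_1-x_j)\lesssim\int G_\tau^+(x_1-y)k_1(y)\,\rd y
 \lesssim BA^{1/2}Q_1(z).
\end{align*}
The right side depends neither on $\tau$ nor on $x_1$. By Lemma
\ref{lem:weight} with $b=(\chi_\tau)_\tau$,
\begin{align*}
 \sum_\tau\int_{|x_1-z|\leq R}|\chi_\tau(D_1)\Psi|^2\,\rd x_1
 \lesssim\int\omega_R(x_1-z)|\Psi|^2\,\rd x_1 .
\end{align*}
Now we use $Q_1\leq Q$ and $\mu_1\leq\mu$, and symmetrize in all variables. The
contribution is at most a constant times
\begin{align}\label{eq:many}
 B^2A^{1/2}R^{-2}\int|\Psi|^2\int\one(\mu(z)>C_0R^2)\,\mu(z)Q(z)\,\rd z\,\rd x .
\end{align}
By Cauchy--Schwarz, $\mu\lesssim RQ$. Since $k^2\leq2k(k-1)+1$, we also have
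$Q^2\leq2\omega_R*(k(k-1))+CR^2$. If $\mu>C_0R^2$ and $C_0$ is large, the last
term is at most $Q^2/2$. Thus the inner integral in \eqref{eq:many} is
$O(R^3\int k(k-1))$. Particles in the same square are within distance $r_0$, so
\eqref{eq:many} is $O(B^2A^{1/2}R\,\cW)$.
\end{proof}

\subsection{The rescaling step}\label{ss:step}

\begin{proposition}\label{prop:step}
Let $K$ be sufficiently large, $R\geq K^5$, $\lambda R^2\geq K$, and
$0<R'\leq K^{-3/2}R$. For every band-limited system there is a band-limited
system of the same statistics whose functionals, marked by primes, satisfy
$\cN'\leq\cN$, $\cT'\leq K^4\cT$,
\begin{align}\label{eq:Wstep}
 \cW'\leq K^C\cT+
 \begin{cases}K^{15/4}\,\cW&\text{for bosons},\\
 CK^5\,\cW&\text{for fermions},\end{cases}
\end{align}
and
\begin{align}\label{eq:Cstep}
 \cC_{\lambda,R}\leq\cC'_{K^3\lambda,R'}+CK^{-1/200}\cN
 +K^C\big(R^2\cW+R^{5/2}\cT\big).
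\end{align}
\end{proposition}

\begin{proof}
It suffices to treat a single wave function $\Psi$.

\emph{Step 1. The new system.} Let $\kappa=K^{-1/100}$. Choose
$0\leq s\leq1$ supported in $[-1+\kappa,1-\kappa]$, equal to one on
$[-1+2\kappa,1-2\kappa]$, and with $|s^{(k)}|\lesssim_k\kappa^{-k}$. Given an
offset $a\in[0,2/K]$, let $a_\tau=a+2\tau/K$. The index $\tau$ runs over the
integers with $|a_\tau|\leq1+1/K$. Put
\begin{align*}
 s_\tau=s(K(\xi_1-a_\tau))\,\vartheta(K^2\eta),\qquad
 \chi_\tau=\sin\big(\tfrac\pi2s_\tau\big),\qquad
 \chi_*=\cos\Big(\tfrac\pi2\sum_\tau s_\tau\Big).
\end{align*}
The $s_\tau$ have disjoint supports, so $J=((\chi_\tau(D))_\tau,\chi_*(D))$ is
an isometry. Derivatives of order $k$ of these symbols are $O_k(K^{2k})$. If
$\xi\in\Omega_h$ and $\chi_*(\xi)\neq0$, then $|\eta|\geq K^{-2}/2$ or $\xi_1$
is within $2\kappa/K$ of $a+(2\Z+1)/K$. Averaging over $a$, we find an offset
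with
\begin{align}\label{eq:garbage}
 \sum_i\|\chi_*(D_i)\Psi\|^2\leq2\kappa\,\cN+4K^4\cT .
\end{align}

The new system consists of the $\tau$-parts of $\Psi$, $\tau\neq*$, each
rescaled by \eqref{eq:rescale} at $a_\tau$. It is band-limited, and the bounds
on $\cN'$ and $\cT'$ are immediate. Write $e_\tau=e_{a_\tau}$. The quantity
$\cW'$ is the left side in Proposition \ref{prop:dyson} with
\begin{align*}
 E_\tau=\{K\tilde x_1(1,0)+K^2\tilde x_2e_\tau:\ |\tilde x|\leq r_0\}.
\end{align*}
We apply that proposition with $K^2$ in place of $R$ and with $A\lesssim K^3$.
In the variables $\tilde\xi$ the function $\chi_\tau$ has bounded support and
derivatives of order $k$ of size $O_k(\kappa^{-k})$. Its inverse Fourier
transform is thus $O(\kappa^{-7}\langle\tilde x\rangle^{-7})$, and we may take
$B\lesssim\kappa^{-7}$. Hence $B^2K^2A^{1/2}\lesssim K^{3.64}$. For fermions
$\Theta\lesssim K$, because
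$|(\xi-\xi')\cdot e_\tau|\leq2|\xi_1-\xi_1'|/K$ for
$\xi,\xi'\in S_h\cap\supp\chi_\tau$. This proves \eqref{eq:Wstep}.

\emph{Step 2. Labelling hardly moves the particles.} Let
$Y_\tau(z)=\sum_{i:\tau_i=\tau}\varphi_R(z-x_i)$ and
$Y=\sum_{\tau\neq*}Y_\tau$. We claim that
\begin{align}\label{eq:label}
 \cC_{\lambda,R}\leq\E\int(Y-\lambda)_+\,\rd z+C\kappa^{1/2}\cN+K^C\cT .
\end{align}
Apply $J$ to one particle at a time, and omit a particle from the density if it
receives the label $*$. Fix all variables except those of the current particle,
and let $g$ be the resulting one-particle function. With $f$ as in
\eqref{eq:increment}, the functional decreases by
\begin{align*}
 \langle g,fg\rangle-\sum_{\tau\neq*}\langle\chi_\tau g,f\chi_\tau g\rangle
 =\langle\chi_*^2g,fg\rangle
 +\sum_{\tau\neq*}\langle\chi_\tau g,[\chi_\tau,f]g\rangle ,
\end{align*}
where $\chi_\tau=\chi_\tau(D)$. We have
$\|[\chi_\tau,f]\|\lesssim R^{-1}\int|x||\chi_\tau^\vee|\lesssim K^2B/R$, so the
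last sum is $O(K^{-1}\|g\|^2)$. Integrating over the other variables, summing
over the particles, and using Cauchy--Schwarz and \eqref{eq:garbage} gives
\eqref{eq:label}.

\emph{Step 3. Nearby particles have the same label.} From now on $\tau$ and
$\tau'$ differ from $*$. Let $\Delta=Y-\max_\tau Y_\tau$. Then
\begin{align*}
 (Y-\lambda)_+\leq\sum_\tau(Y_\tau-\lambda)_++\Delta,\qquad
 \Delta^2\leq\Delta Y\leq\sum_{\tau\neq\tau'}Y_\tau Y_{\tau'} .
\end{align*}
Let $\mu$ count the particles of all labels, including $*$. Since
$\E\int\mu\,\rd z\lesssim R^2\cN$, the Cauchy--Schwarz inequality yields
$\E\int\Delta\,\rd z\lesssim(R^2\cN Z)^{1/2}$, where
\begin{align*}
 Z&=\E\int\sum_{\tau\neq\tau'}\frac{Y_\tau Y_{\tau'}}{\mu}\,\rd z\\
 &\lesssim\frac{n(n-1)}{R^4}\sum_{\tau\neq\tau'}\E\int
 \frac{\one(\tau_1=\tau,\ \tau_2=\tau',\ x_1,x_2\in B(z,R))}
 {1+\mu_{12}(z)}\,\rd z .
\end{align*}
Fix the positions and labels of the particles $3,\dots,n$ in
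$\psi=(1\otimes1\otimes J^{\otimes(n-2)})\Psi$. We apply Lemma
\ref{lem:two}(b) to $\chi_\tau,\chi_{\tau'}$ with $\delta=K^{-2}$, and integrate
over $|r|\leq2R$. In the terms containing $m$ we drop the denominator. The
integrals over $r$ and $z$ each give a factor $O(R^2)$, so by Plancherel these
terms contribute at most $K^C\cW$. The remainders contribute at most
\begin{align*}
 K^CR^{-3/2}\,n(n-1)\iint
 \frac{\omega_R(x_1-z)\omega_R(x_2-z)}{1+\mu_{12}(z)}
 |\sigma(D_1)\psi|^2\,\rd x\,\rd z ,
\end{align*}
where a sum over the labels $\tau_3,\dots,\tau_n$ is understood. By $J^*J=1$ and
Lemma \ref{lem:weight}, we may apply $J$ to the second particle as well, at the
cost of a constant. The measure is then symmetric in the particles
$2,\dots,n$, and
\begin{align*}
 \sum_{j\geq2}\frac{\omega_R(x_j-z)}{1+\mu_{1j}(z)}\leq1 .
\end{align*}
The integral over $z$ now gives a factor $O(R^2)$. Thus
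$Z\leq K^C(\cW+R^{1/2}\cT)$, and
\begin{align}\label{eq:segregate}
 \E\int\Delta\,\rd z\leq K^{-1}\cN+K^C\big(R^2\cW+R^{5/2}\cT\big).
\end{align}

\emph{Step 4. Particles spread along their tubes.} Let $\ell=K^{3/4}R$, and let
$t_1,\dots,t_n$ be independent and uniformly distributed in $[0,\ell]$. Put
$Y^t_\tau(z)=\sum_{i:\tau_i=\tau}\varphi_R(z-x_i-t_ie_\tau)$. We again move one
particle at a time. On $\supp\chi_\tau$,
\begin{align*}
 e_\tau\cdot\xi=\mathrm{const}+\eta(\xi)+K^{-2}h_0(K(\xi_1-a_\tau)),
 \qquad h_0=\tilde h\,\vartheta(\cdot/2).
\end{align*}
The convolution kernel of the last term has first absolute moment $O(1/K)$. So
if $\widehat g$ is supported in $\supp\chi_\tau$ and $f$ satisfies
\eqref{eq:increment}, then
\begin{align*}
 |\langle g,(e_\tau\cdot\nabla f)g\rangle|
 =|\langle g,[e_\tau\cdot D,f]g\rangle|
 \lesssim\|\eta(D)g\|\,\|g\|+(KR)^{-1}\|g\|^2 .
\end{align*}
The same holds for translates of $f$. Integrating along the shifts and summing
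over the particles, we see that replacing $Y_\tau$ by $Y_\tau^t$ changes
$\E\sum_\tau\int(Y_\tau-\lambda)_+\rd z$ by at most
\begin{align}\label{eq:shift}
 C\ell\big((\cN\cT)^{1/2}+(KR)^{-1}\cN\big)\lesssim K^{-1/4}\cN+K^2R^2\cT .
\end{align}

Next we fix the labelled configuration and average over $t$. The mean of
$Y^t_\tau$ is $\overline Y_\tau(z)=\sum_{i:\tau_i=\tau}\overline\varphi(z-x_i)$,
where $\overline\varphi=\ell^{-1}\int_0^\ell\varphi_R(\cdot-te_\tau)\,\rd t$.
Its variance is $O(R^{-2}\overline Y_\tau)$. Hence the average of
$(Y_\tau^t-\lambda)_+$ is at most
\begin{align}\label{eq:lln}
 (\overline Y_\tau-\lambda)_++C(\lambda R^2)^{-1/2}\,\overline Y_\tau .
\end{align}
For $\overline Y_\tau\geq\lambda/2$ this follows from Cauchy--Schwarz. Otherwise
it follows from
$(Y^t_\tau-\lambda)_+\leq(Y_\tau^t-\overline Y_\tau)^2/(2\lambda)$.

Finally, let $\varphi'(x)=K^{-3}\varphi_{R'}(\tilde x)$ and
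$Y'_\tau(z)=\sum_{i:\tau_i=\tau}\varphi'(z-x_i)$. The function $\varphi'$ has
integral one and is supported in the set of points $y(1,0)+te_\tau$ with
$|y|\leq K^{-1/2}R$ and $|t|\leq K^{1/2}R$. Therefore
$\|\overline\varphi-\overline\varphi*\varphi'\|_1\lesssim K^{-1/4}$. By Jensen's
inequality,
\begin{align}\label{eq:jensen}
 \int(\overline Y_\tau-\lambda)_+\,\rd z
 \leq\int(Y'_\tau-\lambda)_+\,\rd z+CK^{-1/4}\#\{i:\tau_i=\tau\}.
\end{align}
The change of variables \eqref{eq:rescale} shows that
$\E\sum_\tau\int(Y_\tau'-\lambda)_+\rd z=\cC'_{K^3\lambda,R'}$. Combining
\eqref{eq:label}--\eqref{eq:jensen} gives \eqref{eq:Cstep}.
\end{proof}

\subsection{Proof of the key bound \eqref{eq:key}}\label{ss:iteration}

For a band-limited bosonic system we abbreviate
\begin{align*}
 \cC_\lambda=\cC_{\lambda,\lambda^{-51/100}},\qquad
 \cE_\lambda=\lambda^{-4/3}\big(\cT+\lambda^{1/50}\cW\big).
\end{align*}
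Let $\epsilon>0$ be a small absolute constant, and let $\lambda\leq\lambda_*$
with $\lambda_*$ small. We apply Proposition \ref{prop:step} with
\begin{align*}
 K=\lambda^{-\epsilon},\qquad R=\lambda^{-51/100},\qquad
 \lambda'=K^3\lambda,\qquad R'=(\lambda')^{-51/100}.
\end{align*}
Its hypotheses hold, as $\lambda R^2=\lambda^{-1/50}$ and $R'=K^{-1.53}R$. Since
$3/50<1/4$ and $K^C\lambda^{1/50}\leq K^{-1}$ for small $\epsilon$, the bound
\eqref{eq:Wstep} gives
\begin{align*}
 \cE'_{\lambda'}
 \leq\lambda^{-4/3}\Big(\cT+K^{3/50-4}\lambda^{1/50}
 \big(K^{15/4}\cW+K^C\cT\big)\Big)\leq(1+K^{-1})\,\cE_\lambda .
\end{align*}
Moreover $R^{5/2}=\lambda^{-1.275}$ and $1.275<\frac43-\frac1{50}$. For small
$\epsilon$, \eqref{eq:Cstep} therefore gives
\begin{align*}
 \cC_\lambda\leq\cC'_{\lambda'}+CK^{-1/200}\cN+K^{-1}\cE_\lambda .
\end{align*}
We iterate with $\lambda_0=\lambda$ and $\lambda_{j+1}=\lambda_j^{1-3\epsilon}$,
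and stop at the first index $l$ with $\lambda_l>\lambda_*$. The numbers
$\ln K_j=\epsilon\ln(1/\lambda_j)$, $j<l$, form a geometric sequence whose
smallest term is at least $\epsilon\ln(1/\lambda_*)$. So
$\sum_{j<l}K_j^{-1/200}$ is as small as we please, uniformly in $\lambda$, if
$\lambda_*$ is small. We fix $\lambda_*$ accordingly. The final system then
satisfies
\begin{align}\label{eq:final}
 \cE^{(l)}_{\lambda_l}\leq2\cE_\lambda,\qquad
 \cC_\lambda\leq\cC^{(l)}_{\lambda_l}+\tfrac14\cN+\cE_\lambda .
\end{align}

Now $\lambda_*<\lambda_l\leq\lambda_*^{1-3\epsilon}$, so
$R_l=\lambda_l^{-51/100}\lesssim1$ and $\varphi_{R_l}\leq\lambda_l$. Thus a
single particle creates no excess density, and $\cC^{(l)}_{\lambda_l}$ is at
most the expected number of ordered pairs within distance $2R_l$. We apply
Proposition \ref{prop:dyson} with one cutoff, equal to one on
$\{|\xi|\leq3\}\supset\Omega_h$, and with $E=B(0,2R_l)$. This gives
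$\cC^{(l)}_{\lambda_l}\lesssim\cW^{(l)}+\cT^{(l)}\lesssim
\cE^{(l)}_{\lambda_l}$. Together with \eqref{eq:final} it proves
\eqref{eq:key}. \qed

\subsection{Lower bound}\label{ss:reduction}

It remains to extract a band-limited system from a state of the gas.

\begin{lemma}\label{lem:reduction}
Let $\rho$ be small and $N\geq1/\rho$. Let $\Psi$ be a normalized symmetric or
antisymmetric function supported in $\Lambda^N$, with energy $E\leq\rho N$. Then
there is a band-limited system of the same statistics with
\begin{align*}
 \cN\gtrsim N,\qquad\cT+\cW\lesssim E,\qquad\cC_{\lambda,R}\geq\tfrac12\cN
\end{align*}
for $\lambda=c\rho$ and all $R\leq1/\rho$.
\end{lemma}

\begin{proof}
The curve $S$ bounds a strictly convex domain. Given $\xi_0\in S$, a parabolic
rescaling of a short arc provides affine frequency coordinates in which
$\xi_0=0$ and $S\cap\{\xi_2\leq200\}\subset S_h$. Here $h$ agrees with $t^2/2$
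outside a fixed interval and is close to it in $C^2$. In these coordinates
$\sigma$ is bounded, Lipschitz, and zero on $S$, so $|\sigma|^2\lesssim T$ by
(A1). Let $0\leq\chi\leq1$ be smooth, supported in $\Omega_h$, and equal to one
near $0$. Finitely many of the sets $\{\chi=1\}$ cover a neighborhood of $S$. We
choose the $B_k$ so that the corresponding functions $h$ are normalized. We
choose $r_0$ so that $v\gtrsim1$ on $\{|x|\leq r_0\}$ in each of the dual
coordinate systems.

Outside this neighborhood $T\gtrsim1$, and $E\leq\rho N$. Hence there are one of
these patches and a component $s\in\{1,\dots,\nu\}$, with projection $\Pi_s$,
such that $\sum_i\|\chi(D_i)\Pi_{s,i}\Psi\|^2\gtrsim N$. We work in the
coordinates of this patch. Label the particles by their components. The $s$-part
of $\Psi$ satisfies $\cT+\cW\lesssim E$. To it we apply the isometry
$(\chi(D),(1-\chi^2)^{1/2}(D))$, and we keep the part with the first label. This
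system is band-limited and has $\cN\gtrsim N$. It still satisfies
$\cT+\cW\lesssim E$, by Proposition \ref{prop:dyson} with the single cutoff
$\chi$, $R=1$, and the set $\{|x|\leq r_0\}$.

In the new coordinates $\Lambda\subset B(0,C_1L)$, where $C_1\geq1$ and
$L\geq1/\rho\geq R$. By the decay of $\chi^\vee$, the expected number of kept
particles outside $B(0,2C_1L)$ is $O(N/L)$. Restricting the $z$-integral to
$B(0,3C_1L)$ we obtain
$\cC_{\lambda,R}\geq\cN-CN/L-C\lambda L^2$. This is at least $\cN/2$ if $c$ and
$\rho$ are small.
\end{proof}

Let $\Psi$ be a symmetric state with energy $E$. If $E>\rho N$, the lower bound
in \eqref{eq:main} holds for $\Psi$. Otherwise Lemma \ref{lem:reduction} and
\eqref{eq:key} give $N\lesssim\cN/4\lesssim\rho^{-4/3}E$. This completes the
proof of Theorem \ref{thm:main}. \qed

\section{Further results}

We give two more applications of the rescaling step. The first concerns
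fermions, for which the iteration stops earlier. The second concerns lattice
models.

\subsection{Fermions}

\begin{theorem}\label{thm:fermi}
Assume {\rm(A1)--(A3)} and let $v$ be bounded. For every $\epsilon>0$ there is
$\rho_0>0$ such that
\begin{align*}
 \rho^{3/2+\epsilon}\leq\frac{E^-(N,\rho)}{N}\leq C\rho^{3/2}
\end{align*}
for $0<\rho\leq\rho_0$ and all $N$ that are sufficiently large in terms of
$\rho$.
\end{theorem}

\begin{proof}
\emph{Upper bound.} Since $v\geq0$, Lieb's variational principle \cite{Li}
bounds $E^-$ by the Hartree--Fock energy of any operator $0\leq\gamma\leq1$ on
$L^2(\Lambda;\C^\nu)$ with trace $N$. Fix $0\leq g_0\leq1$, smooth, non-zero,
and supported in the unit square, and let $g=g_0(\cdot/L)$. We take
$\gamma=g\gamma_0g$, where $\gamma_0$ is the multiplier
$\one_{\mathcal F}(\xi)|\bu(\xi)\rangle\langle\bu(\xi)|$. Here $\mathcal F$ is
the $\delta$-neighborhood of the arc of $S$ of length $\rho^{1/4}$ centered at
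$\xi_*$. The trace condition fixes $\delta\sim\rho^{3/4}$, independently of $L$.
As $L\to\infty$, the kinetic energy per particle tends to the average of
$\langle\bu,T\bu\rangle$ over $\mathcal F$, which is $O(\rho^{3/2})$. The direct
and exchange terms together are at most a constant times
\begin{align*}
 L^2\int v(x)\iint_{\mathcal F\times\mathcal F}
 \Big(1-|\langle\bu(\xi),\bu(\xi')\rangle|^2\cos((\xi-\xi')\cdot x)\Big)
 \rd\xi\,\rd\xi'\,\rd x .
\end{align*}
The bracket is $O(\rho^{1/2})$ on the support of $v$, so this is
$O(L^2\rho^{5/2})=O(N\rho^{3/2})$.

\emph{The Pauli principle.} We claim that band-limited fermionic systems satisfy
\begin{align}\label{eq:pauli}
 \cC_{\lambda,R}\leq\tfrac18\cN+C\lambda^{-2}\cT
 \qquad\text{if $\lambda R^2$ is large.}
\end{align}
Let $\Pi$ be the projection onto frequencies with $|\xi_1|\leq1$ and
$|\eta|\leq c\lambda$. Apply $(\Pi,1-\Pi)$ to one particle at a time, and keep
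the particles with the first label. For $0\leq f\leq1$ we have
$|\langle g,fg\rangle-\langle\Pi g,f\Pi g\rangle|\leq2\|g\|\|(1-\Pi)g\|$. So
this changes $\cC_{\lambda,R}$ by at most $2(c\lambda)^{-1}(\cN\cT)^{1/2}$. An
antisymmetric function whose frequencies lie in a set of area $4c\lambda$ has
one-particle density at most $c\lambda$ times its squared norm. Applying this
with one position fixed, we bound the two-particle density of the kept particles
by $c\lambda$ times their one-particle density. For their smeared density $Y$
this gives $\E\int Y^2\leq(c\lambda+CR^{-2})\cN$. As
$(Y-\lambda)_+\leq Y^2/(4\lambda)$, the claim follows for small $c$.

\emph{Lower bound.} Fix an integer $l\geq10$, and start from the system of Lemma
\ref{lem:reduction} with $\lambda=c\rho$. Put $K=\lambda^{-1/(4l)}$,
$\lambda_j=K^{3j}\lambda$, and $R_j=(K/\lambda_j)^{1/2}$ for $0\leq j\leq l$.
Then $\lambda_l=\lambda^{1/4}$ and $K^5\leq R_j\leq1/\rho$, so we may apply
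Proposition \ref{prop:step} $l$ times. We obtain
$\cT^{(j)}\lesssim K^{4j}E$ and $\cW^{(j)}\lesssim_lK^{5j+C}E$. Since
$K^j\leq\lambda^{-1/4}$,
\begin{align*}
 R_j^2\cW^{(j)}+R_j^{5/2}\cT^{(j)}
 \lesssim_lK^C\big(\lambda^{-1}K^{2j}+\lambda^{-5/4}K^{j/4}\big)E
 \lesssim K^C\lambda^{-3/2}E .
\end{align*}
Also $\lambda_l^{-2}\cT^{(l)}\lesssim\lambda^{-3/2}E$. If $\rho$ is small in
terms of $l$, then \eqref{eq:Cstep} and \eqref{eq:pauli} yield
\begin{align*}
 \tfrac12\cN\leq\cC_{\lambda,R_0}\leq\tfrac14\cN+C_lK^C\lambda^{-3/2}E .
\end{align*}
Thus $E\gtrsim_lN\rho^{3/2+C/(4l)}$, and it remains to take $l$ large.
\end{proof}

\subsection{Lattice bosons}

We now consider \eqref{eq:H} in $\ell^2(\Z^2;\C^\nu)^{\otimes N}$. The symbol
$T$ is periodic and satisfies (A1) and (A2), with distances measured to
$S+2\pi\Z^2$. The interaction is $v=U\one_{\{0\}}$ with $0<U\leq\infty$.

\begin{theorem}\label{thm:lattice}
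If the diameter of $S$ is less than $\pi$, then the conclusion of Theorem
\ref{thm:main} holds for the lattice model.
\end{theorem}

\begin{proof}
For the upper bound we restrict the wave packets of Subsection \ref{ss:upper} to
$\Z^2$. In place of $\bu_1$ we use a trigonometric polynomial that agrees with
$\bu$ to first order at $\xi_*$.

For the lower bound only Lemma \ref{lem:reduction} has to be adapted. We select
a patch and a component as before, and denote the lattice in the new coordinates
by $\Gamma$. By the assumption on the diameter, the translates of $S+S$ by the
dual lattice are disjoint. Taking the arcs short, we may assume that
$\{|p|\leq20\}$ meets only $S+S$ itself and is disjoint from its own translates.
Let $r_0$ be less than a third of the spacing of $\Gamma$. Let $\phi\geq0$ be
smooth, supported in $B(0,r_0/2)$, and of $L^2$ norm one. The map
$\iota f=\sum_{k\in\Gamma}f(k)\phi(\cdot-k)$ is an isometry. It commutes with
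periodic multipliers and turns the number of ordered on-site pairs into $\cW$.
Also $\widehat{\iota f}=\widehat\phi\,\widehat f$ with $|\widehat\phi|\gtrsim1$
on $\supp\chi$. We construct the band-limited system from
$\iota^{\otimes N}\Psi$ as in Lemma \ref{lem:reduction}. All its properties
follow as before, except for $\cW\lesssim E$.

To prove this, let $\sigma_0$ be a smooth periodic real function that vanishes
exactly on $S$ and its translates, with non-zero gradient there. Then
$\sigma_0^2\lesssim T$. For symmetric $\psi\in\ell^2(\Gamma^2)$ and
$|x_1-x_2|\leq r_0$ we claim that
\begin{align}\label{eq:lattice}
\begin{split}
 &|\chi(D_1)\chi(D_2)\iota^{\otimes2}\psi(x_1,x_2)|^2
 \lesssim\sum_k\omega_1(k-x_1)|\psi(k,k)|^2\\
 &\qquad+\sum_{i=1,2}\sum_{k,k'}\omega_1(k-x_1)\omega_1(k'-x_1)
 |\sigma_0(D_i)\psi(k,k')|^2 .
\end{split}
\end{align}
We may assume that $x_1$ lies in a fixed cell. The left side is then
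$|\int a\widehat\psi\,|^2$, where $a$ is a symmetric function on the product of
two tori, supported in $\supp\chi\times\supp\chi$, with uniformly bounded
derivatives. Step 1 of Appendix \ref{app} provides $m\in C^9$, supported in
$\{|p|\leq20\}$ and extended periodically, such that $a=m(\xi+\xi')$ on
$S\times S$. By Taylor's formula,
$a=m(\xi+\xi')+b_1\sigma_0(\xi)+b_2\sigma_0(\xi')$ with $b_1,b_2$ bounded in
$C^8$. Expanding $m,b_1,b_2$ in Fourier series and using Cauchy--Schwarz gives
\eqref{eq:lattice}.

We now repeat the proof of Proposition \ref{prop:dyson} with $R=1$. In the case
of few neighbors we use \eqref{eq:lattice} instead of Lemma \ref{lem:two}, so
that $\sigma_0$ takes the place of $\sigma$. The case of many neighbors is
unchanged. This gives $\cW\lesssim E$.
\end{proof}

\appendix

\section{Proof of the two-body estimate}\label{app}

Here we prove Lemma \ref{lem:two}. We write $p=\xi+\xi'$ and $q=(\xi-\xi')/2$
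for the variables dual to $X=(x_1+x_2)/2$ and $x_1-x_2$.

\emph{Step 1. The multiplier.} Let
$a(\xi,\xi')=\chi(\xi)\chi'(\xi')\e^{\I q\cdot r}$. The function to be
decomposed is $(a(D)\psi)(X,X)$. By the symmetry of $\psi$ we may replace $a$ by
$a_\pm=\frac12(a(\xi,\xi')\pm a(\xi',\xi))$. In the same way $\psi^\flat$
corresponds to the symbol $\widehat\beta_\pm(q)$. Hence
\begin{align*}
 \cR(X)=(F(D)\psi)(X,X),\qquad F=a_\pm-m(p)\widehat\beta_\pm(q).
\end{align*}
We choose $m$ so that $F$ vanishes on $S_h\times S_h$. For the pair of points of
$S_h$ with first coordinates $t\pm u$ we have $q_1=u$ and
\begin{align*}
 p=(2t,\,2h(t)+w^2),\qquad
 w=u\Big(\int_{-1}^1(1-|s|)h''(t+su)\,\rd s\Big)^{1/2}.
\end{align*}
The map $(t,u)\mapsto(t,w)$ is a diffeomorphism, odd in $u$, with uniform bounds
on bounded sets. Note that $\widehat\beta_-=\I q_1\widehat\beta$, and that
$\widehat\beta$ is even and at least $\frac12$ for $|q|\leq5$. So the
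restriction $f$ of $a_\pm/\widehat\beta_\pm$ to $S_h\times S_h$, extended by
zero off the support of $a_\pm$, is a smooth function of $(t,w)$. It is even in
$w$, and $\|f\|_{C^{18}}\lesssim R^{19}$. We define
\begin{align*}
 m(2t,2h(t)+w^2)=f(t,w).
\end{align*}

In case (a) we use Whitney's argument for even functions \cite{Wh}. The
derivative of $f$ with respect to $w^2$ is
$\frac12\int_0^1\partial_w^2f(t,sw)\,\rd s$, which is again even. Iterating, we
get $\|m\|_{C^9}\lesssim R^{19}$ on $\{p_2\geq2h(p_1/2)\}$. For $y>0$ we set
\begin{align*}
 m(2t,2h(t)-y)=\vartheta(y)\sum_{k=1}^{10}c_k\,m(2t,2h(t)+ky),
\end{align*}
where $\sum_kc_k(-k)^j=1$ for $0\leq j\leq9$. This extension is $C^9$ with the
same bound. Since $a_+=\chi(\xi)\chi(\xi')\cos(q\cdot r)$ and
$a_-=\I\chi(\xi)\chi(\xi')\sin(q\cdot r)$, we have
$|f|\lesssim\Theta|\chi(\xi)|$. This gives the stated bound on $m$.

In case (b), $f$ is supported where $|w|\gtrsim\delta$, and we extend $m$ by
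zero. Then $|m|\lesssim\delta^{-1}$ and
$|\partial^\alpha m|\lesssim\delta^{-C}R^{|\alpha|}$ for $|\alpha|\leq9$.

In both cases $F$ vanishes on $S_h\times S_h$, is supported in $\{|p|\leq20\}$,
and satisfies
\begin{align*}
 |\partial^\alpha F|\lesssim MR^{|\alpha|}\langle q\rangle^{-2},
 \qquad|\alpha|\leq9 .
\end{align*}

\emph{Step 2. Division.} Let $d=R^{-1}+|\sigma(\xi)|+|\sigma(\xi')|$. We claim
that $F=b_1\sigma(\xi)+b_2\sigma(\xi')$, where $b_1,b_2$ are supported in
$\{|p|\leq30\}$ and
\begin{align}\label{eq:b}
 |\partial^\alpha b_i|\lesssim MR^{|\alpha|}\langle q\rangle^{-2}d^{-1},
 \qquad|\alpha|\leq8 .
\end{align}
Let $\vartheta_R=\vartheta(R\eta(\xi))\vartheta(R\eta(\xi'))$ and
$\xi^s=(\xi_1,h(\xi_1)+s\eta(\xi))$. We take
\begin{align*}
 b_1=\vartheta_R\int_0^1(\partial_{\xi_2}F)(\xi^s,\xi'^s)\,\rd s
 +\frac{(1-\vartheta_R)F\,\overline{\sigma(\xi)}}
 {|\sigma(\xi)|^2+|\sigma(\xi')|^2},
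\end{align*}
and define $b_2$ in the same way with the roles of $\xi$ and $\xi'$ exchanged.
On the support of the first term $|p|\leq22$ and
$|\eta(\xi)|,|\eta(\xi')|\leq1/R$. There $|\xi|,|\xi'|\leq100$, so
$\sigma=\eta$ and $d\sim1/R$. On the support of the second term
$|\sigma(\xi)|+|\sigma(\xi')|\geq1/(2R)$, by \eqref{eq:far}. The identity now
follows from Taylor's formula, and \eqref{eq:b} from the Leibniz rule.

Fix $|p|\leq30$ and $\epsilon<\frac12$. By \eqref{eq:far}, the condition
$|\sigma(\xi)|+|\sigma(\xi')|\leq\epsilon$ implies
\begin{align*}
 |p_2-h(\tfrac{p_1}2+q_1)-h(\tfrac{p_1}2-q_1)|\leq\epsilon,\qquad
 |\eta(\xi)|\leq\epsilon .
\end{align*}
Since $h''\geq\frac12$, the first inequality confines $q_1$ to a set of measure
$O(\epsilon^{1/2})$. The second then confines $q_2$ to an interval of length
$2\epsilon$. Summing over dyadic $\epsilon\geq1/R$ we find
$\int\langle q\rangle^{-4}d^{-2}\,\rd q\lesssim R^{1/2}$. Thus
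\begin{align}\label{eq:bL2}
 \sup_p\|\partial^\alpha b_i(p,\cdot)\|_{L^2(\rd q)}
 \lesssim MR^{|\alpha|+1/4},\qquad|\alpha|\leq8 .
\end{align}

\emph{Step 3. The weighted bound.} Regard $g(x_1,x_2)$ as a function of $X$ with
values in $\cH=L^2(\omega_R(y)^2\rd y;\cK)$, where $y=x_1-x_2$. Then
$g\mapsto(b_i(D)g)(X,X)$ is a Fourier multiplier in $X$ with values in the
operators from $\cH$ to $\cK$. At frequency $p$ it is given by integration
against the Fourier transform of $b_i(p,\cdot)$. By Plancherel, its norm is at
most a constant times
$\sum_{|\gamma|\leq4}R^{-|\gamma|}\|\partial_q^\gamma b_i(p,\cdot)\|_{L^2}$, and
likewise for its derivatives in $p$. So \eqref{eq:bL2} and Lemma
\ref{lem:weight} with $k=2$ give
\begin{align*}
 \int_{|X-z|\leq2R}|(b_i(D)g)(X,X)|^2\,\rd X
 \lesssim M^2R^{1/2}\int\omega_R(X-z)^2\omega_R(y)^2|g|^2 .
\end{align*}
Finally, $\omega_R(X-z)\omega_R(y)\lesssim\omega_R(x_j-z)$ for $j=1,2$. Taking
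$g=\sigma(D_i)\psi$ proves the lemma. \qed

\end{document}
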